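# Milnor K-theory and forms in many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study what the existence of zeros of forms in many variables can force on Milnor K-theory mod $p$. Every field of characteristic zero embeds in a $C_r$ field so that $K^M_n/p$ injects for $n\le r$ and vanishes for $n>r$. For every prime $p\ge5$ we construct a field over which all smooth hypersurfaces satisfying the $C_2$ inequality have points, but which carries a division algebra of exponent $p$ and index $p^2$. Finally, we deduce the Kato–Kuzumaki conjecture on zero-cycles over $p$-adic fields from resolution of singularities.

## Introduction

Let $k$ be a field and $p$ a prime. Vial [V] showed that all operations on $K^M_*/p$ are spanned by divided powers. These operations relate different degrees through the *length* of an element, the least number of symbols of which it is a sum. For instance, if $p$ is odd and all elements of $K_2^M(k)/p$ have length at most $l$, then $K^M_n(k)/p=0$ for $n\ge 2l+2$ (Kahn; see [V, §2.2]).

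The main general source of bounds on lengths is Diophantine. A field is $C_r$ if every hypersurface of degree $d$ in $\mathbf P^N$ with $N\ge d^r$ has a rational point. For such a field containing $\mu_p$, Matzri [M] bounds lengths in $K_2^M/p$ by $p^{r-1}-1$, and Krashen and Matzri [KM] prove that $K_n^M/p$ vanishes for large $n$. Two old problems ask for the precise relation when $r=2$.

* Artin [A] asked whether index equals exponent for all central simple algebras over a $C_2$ field. This is known for 2-primary and 3-primary algebras (see [CT]).
* Kato and Kuzumaki [KK] conjectured that over a $p$-adic field, every hypersurface with $N\ge d^2$ has a zero-cycle of degree 1. Terjanian's example shows that it need not have a rational point.

We approach these problems through characteristic numbers of the varieties involved. Our results are the following.

**Theorem 1.** *Let $k$ be a field of characteristic $0$, $p$ a prime and $r\ge1$.*

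1. *Let $X\subset\mathbf P^N_k$ be defined by forms of degrees $d_1,\dots,d_s$ with $N\ge\sum d_j^r$. There is a point $x\in X$ such that $K_n^M(k)/p\to K_n^M(k(x))/p$ is injective for all $n\le r$.*
2. *There is an extension $F/k$ over which every such system of forms has a non-trivial zero, such that $K_n^M(k)/p\to K_n^M(F)/p$ is injective for $n\le r$, and $K^M_n(F)/p=0$ for $n>r$.*

No assumption is made on the singularities of $X$. Pfister forms and reduced norms show that the bound in (1) cannot be lowered in general. For quadrics, (1) follows from [OVV].

**Theorem 2.** *Let $p$ be a prime, $r\ge2$, and $1\le m\le (p^r-2)/(2p-2)$. There is a field $F\supset\mathbf C$ such that*

* *every smooth hypersurface of degree $d$ in $\mathbf P^N_F$ with $N\ge d^r$ has a rational point;*
* *$F$ carries a division algebra of exponent $p$ and index $p^m$, whose class has length $m$ in $K_2^M(F)/p$.*

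For $r=2$ one can take $m=2$ exactly when $p\ge5$. So the version of Artin's question for smooth forms has a negative answer at every prime where his question is open. For general $r$, the value of $m$ is about half of Matzri's upper bound.

The *index* of a variety is the gcd of the degrees of its closed points. Over a $p$-adic field $K$, a *regular model* of a variety is a regular, flat, projective $\mathcal O_K$-scheme having that variety as its generic fibre.

**Theorem 3.** *Let $K$ be a finite extension of $\mathbf Q_p$. Let $X\subset\mathbf P^N_K$ be defined by forms of degrees $d_1,\dots,d_s$ with $N\ge\sum d_j^2$.*

1. *If $X$ is a smooth complete intersection of these forms and has a regular model, then $X$ has index $1$.*
2. *If every smooth projective $K$-variety has a regular model, then $X$ has index $1$, whatever its singularities.*
3. *In all cases, the index of $X$ is a power of $p$.*

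The previous results at the prime $p$ that we know of concern a single form of prime degree [KK] and systems of quadrics (Heath-Brown [HB], Leep [L]). Wittenberg [W] proved the companion statement for norms in $K_1$ when $N\ge d$. Part (3) is included for completeness; the point of the theorem is the $p$-part.

**What is not proved.** We have not removed the word "smooth" from Theorem 2, nor the hypothesis on models from Theorem 3. This paper therefore does not settle Artin's question itself, nor the unconditional Kato–Kuzumaki conjecture. Proposition 3.2 shows that singularities do matter for the first.

Several ideas are borrowed. Towers of function fields go back to Merkurjev. The notion of isotropy in section 2 is a form of Vishik's isotropy for Morava K-theory [Vi, DV], and the use of such numbers to control Milnor K-theory is due to Voevodsky and Rost (see also [SS]). Topological K-theory was applied to the index by Antieau–Williams and by Hotchkiss. Section 4 is one height above the theorem of Esnault, Levine and Wittenberg [ELW], and is modelled on the fixed point theorem of Conner and Floyd.

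Section 1 collects facts on cobordism and norm varieties. Theorems 1, 2 and 3 are proved in sections 2, 3 and 4.

## 1. General facts

### 1.1. The Lazard ring

Put $e(z)=z+b_1z^2+b_2z^3+\cdots\in\mathbf Z[\mathbf b][[z]]$. The coefficients of the formal group law
$$x\oplus y=e\big(e^{-1}(x)+e^{-1}(y)\big)$$
generate the Lazard ring $\mathbb L\subset\mathbf Z[\mathbf b]$, graded by dimension. Write $[d](t)$ for the formal multiple of $t$ by $d$.

Fix a prime $p$. Let $v_i\in\mathbb L_{p^i-1}$ be the coefficient of $t^{p^i}$ in $[p](t)$, so that $v_0=p$. Put $I_r=(v_0,\dots,v_{r-1})$. We use three standard facts [R, S].

**(L1)** The ring $\mathbb L/p$ is a domain in which $v_1\ne0$. Over it, $[p](t)=V(t^p)$ for a series $V(w)=v_1w+\cdots$.

**(L2)** The elements of $\mathbb L$ whose Chern numbers are all divisible by $p$ form the ideal $(v_0,v_1,\dots)$. The additive Chern number $s_d$ vanishes on decomposable elements. It is divisible by $p$ on $\mathbb L_d$ when $d=p^r-1$.

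**(L3)** A formal group law of height $r$ over $\mathbf F_p$ gives a ring homomorphism $\kappa_r:\mathbb L\to\mathbf F_p$ that kills $I_r$ but not $v_r$. Under $\kappa_r$, the series $[d](t)$ becomes $t^{d_p^r}$ times a unit, where $d_p$ is the largest power of $p$ dividing $d$.

We fix one such $\kappa_r$ for each $r$.

### 1.2. Characteristic numbers

Let $c$ be the multiplicative characteristic class with $c(L)=e(z)/z$ for a line bundle $L$, where $z=c_1(L)$. Let $Y$ be a projective local complete intersection over a field, with virtual tangent bundle $T_Y$. For line bundles $L_i$ and a power series $G$ over $\mathbb L$, put
$$\int_YG(L_1,\dots,L_n)=\deg\Big(G\big(e(c_1L_1),\dots,e(c_1L_n)\big)\,c(-T_Y)\Big),\qquad [Y]=\int_Y1 .$$
Multiplying the integrand by $e(c_1\mathcal O(D))$, for an effective Cartier divisor $D$, amounts to integrating over $D$.

**Lemma 1.1.** *These numbers lie in $\mathbb L$.*

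**Proof.** We may assume that the field is algebraically closed. Writing each $L_i$ as a quotient of very ample bundles and cutting by general sections reduces us to $[Y]$. By the Hattori–Stong theorem [S], an element of $\mathbb L\otimes\mathbf Q$ lies in $\mathbb L$ if its K-theory characteristic numbers are integers. By Riemann–Roch [F, 18.3], those of $[Y]$ are Euler characteristics of integral polynomials in the exterior powers of $T_Y$. ∎

### 1.3. Algebraic cobordism

Let $k$ have characteristic $0$ and let $\Omega$ be algebraic cobordism [LM]. It satisfies the projective bundle formula and has right exact localization sequences. The map $Y\mapsto[Y]$ identifies $\Omega_*(k)$ with $\mathbb L$.

We use the generalized degree formula [LM, Theorem 4.4.7]. The $\mathbb L$-module $\Omega_*(X)$ is generated by resolutions $\tilde Z\to X$ of the integral closed subschemes $Z\subset X$. If $X$ is smooth and connected, and $Y\to X$ is projective with $Y$ smooth and generic fibre $Y_\eta$, then
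$$[Y\to X]=[Y_\eta]\cdot1+\sum a_i[\tilde Z_i\to X],\qquad a_i\in\mathbb L,\quad Z_i\ne X. \tag{1}$$

### 1.4. Norm varieties

A field is *$p$-special* if all its finite extensions have $p$-power degree. Let $k$ be $p$-special of characteristic $0$, and let $\theta\in K_n^M(k)/p$ be a non-zero symbol, with $n\ge2$.

**(N1)** (Rost; see [SJ].) There is a smooth projective variety $R_\theta$ of dimension $d=p^{n-1}-1$ with $s_d(R_\theta)\not\equiv0\pmod{p^2}$, having the following property. An extension $E/k$ kills $\theta$ if and only if $R_\theta$ has a closed point of degree prime to $p$ over $E$.

**(N2)** ([OVV] for $p=2$, and [MS, Theorem 2.1].) An element of $K_n^M(k)/p$ that dies in every extension killing $\theta$ is a multiple of $\theta$.

For $n=1$ and $\theta=\{a\}$ we put $R_\theta=\operatorname{Spec}k(a^{1/p})$. The splitting criterion and (N2) then follow from Kummer theory.

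## 2. Milnor K-theory of $C_r$ fields

In this section all fields have characteristic $0$. We fix $p$ and $r$, and write $\kappa=\kappa_r$ and $h=\Omega\otimes_{\mathbb L,\kappa}\mathbf F_p$.

### 2.1. Isotropic varieties

**Definition 2.1.** A projective $k$-scheme $X$ is *$r$-isotropic* if there is a morphism $Y\to X$ with $Y$ smooth, projective and connected, and $\kappa([Y])\ne0$. Equivalently, the push-forward $h(X)\to\mathbf F_p$ is non-zero.

This property is preserved by field extensions. It holds if $X$ has a closed point of degree prime to $p$.

**Lemma 2.2.** *Let $X\subset\mathbf P^N$ be defined by forms $f_j$ of degrees $d_j$, with $N\ge\sum (d_j)_p^{\,r}$. Then $X$ is $r$-isotropic. If $X$ is a complete intersection of the $f_j$, there is $G\in\mathbf Z[x]$ with $\kappa\big(\int_XG(\mathcal O(1))\big)=1$.*

**Proof.** We have $h(\mathbf P^N)=\mathbf F_p[x]/x^{N+1}$, where $x$ is the first Chern class of $\mathcal O(1)$ and $x^N$ is the class of a point.

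Let $\xi$ be a class on a closed subscheme $Z$. The product $[d_j](x)\,\xi$ vanishes on the open subset of $Z$ where $f_j\ne0$. By localization it comes from $Z\cap\{f_j=0\}$. Applying this to each $j$ in turn shows that $\prod_j[d_j](x)$ lies in the image of $h(X)$.

This image is an ideal, and by (L3) the product is a unit times $x^a$ with $a\le N$. Hence $G(x)\prod_j[d_j](x)=x^N$ for some polynomial $G$. Both assertions follow. ∎

**Lemma 2.3.** *Let $X$ be smooth, projective, connected and $r$-isotropic, and let $Z$ be projective. If $Z_{k(X)}$ is $r$-isotropic, then so is $Z$.*

**Proof.** Choose $Y_\eta\to Z_{k(X)}$ with $\kappa([Y_\eta])\neq0$. By spreading out and resolving singularities, $Y_\eta$ is the generic fibre of a morphism $f:Y\to X$, where $Y$ is smooth and projective and maps to $Z$.

Classes of positive codimension generate a nilpotent ideal of $\Omega^*(X)$. So (1) shows that $u=f_*1$ is a unit in $h(X)$. Choose $\xi\in h(X)$ with non-zero push-forward to $\mathbf F_p$. Then $f_*f^*(u^{-1}\xi)=\xi$. Thus $Y$ is $r$-isotropic, and so is $Z$. ∎

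**Lemma 2.4.** *Let $\theta$ be a non-zero symbol of degree $n$ over a $p$-special field. Then $R_\theta$ is not $r$-isotropic if $1\le n\le r$, and it is $r$-isotropic if $n=r+1$.*

**Proof.** All closed points of $R_\theta$ have degree divisible by $p$. By (L2), every smooth projective $Z$ mapping to $R_\theta$ therefore has $[Z]\in(v_0,v_1,\dots)$.

Suppose $n\le r$. The module $\Omega_*(R_\theta)$ is generated by such $Z$ with $\dim Z<p^r-1$. For reasons of degree $[Z]\in I_r$, so $\kappa([Z])=0$.

Suppose $n=r+1$, and put $d=p^r-1$. Then $[R_\theta]=av_r+u$ with $a\in\mathbf Z$ and $u\in I_r\cap\mathbb L_d$. By (L2), $p^2$ divides both $s_d(u)$ and $s_d(pv_r)$. So (N1) forces $p\nmid a$, and $\kappa([R_\theta])\ne0$. ∎

**Proposition 2.5.** *Let $X$ be smooth, projective, connected and $r$-isotropic. Then $K_n^M(k)/p\to K_n^M(k(X))/p$ is injective for $n\le r$.*

**Proof.** The case $n=0$ is clear. Let $n\ge1$ and $0\ne\alpha\in K^M_n(k)/p$. We first make $\alpha$ a symbol, as in [OVV].

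Among the extensions $L/k$ with $\alpha_L\ne0$, choose one over which the length $l$ of $\alpha$ is minimal. Extensions of degree prime to $p$ are injective on $K_n^M/p$, so we may take $L$ to be $p$-special. Write $\alpha_L=\theta_1+\dots+\theta_l$. An extension killing $\theta_1$ shortens $\alpha$, and hence kills it. By (N2), $\alpha_L$ is a non-zero multiple of $\theta_1$.

Some connected component $X'$ of $X_L$ is $r$-isotropic. If $\alpha$ died in $k(X)$, then $\theta_1$ would die in $L(X')$. The variety $R_{\theta_1}$ would then be $r$-isotropic over $L(X')$ by (N1), and over $L$ by Lemma 2.3. This contradicts Lemma 2.4. ∎

### 2.2. Proof of Theorem 1

(1) By Lemma 2.2 there is a morphism $Y\to X$ as in Definition 2.1. Let $x$ be the image of the generic point of $Y$. Then $k(x)\subset k(Y)$, and Proposition 2.5 applies to $Y$.

(2) Well-order the $r$-isotropic projective $k$-schemes. Treat them in turn: over the field constructed so far, choose $Y\to X$ as in Definition 2.1, and pass to the function field of $Y$. Take unions at limit stages. Repeat the whole process countably many times, and let $F$ be the union.

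Every $r$-isotropic projective $F$-scheme is defined, and $r$-isotropic, at some stage. It therefore has an $F$-point. In particular $F$ is $p$-special, and Lemma 2.2 provides the required zeros.

By Proposition 2.5, each step is injective on $K^M_n/p$ for $n\le r$. Hence so is $k\subset F$. By Lemma 2.4 and (N1), $F$ has no non-zero symbol of degree $r+1$. ∎

**Corollary 2.6.** *The $p$-primary part of the Brauer group of any field of characteristic $0$ injects into the Brauer group of a $C_2$ extension. For every $r\geq1$ there is a $C_r$ field of level $2^r$.*

**Proof.** For the first statement, apply Theorem 1 to $k(\mu_p)$ with $r=2$, and use the Merkurjev–Suslin theorem.

For the second, take $k=\mathbf Q$ and $p=2$. Then $\{-1\}^r\ne0$ over $F$, so the sum of $2^r$ squares is anisotropic. The sum of $2^r+1$ squares is isotropic because $F$ is $C_r$. ∎

## 3. Lengths and smooth hypersurfaces

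### 3.1. Index reduction

**Proposition 3.1.** *Let $k$ have characteristic $0$, and let $A$ be a central simple $k$-algebra of index $p^m$. Let $X\subset\mathbf P^N_k$ be a smooth hypersurface of degree $d$, and put $q=d_p$. If*
$$N\ge 2m(q-1)+2,$$
*then $A_{k(X)}$ has index $p^m$.*

For quadrics and $p=2$ this is the sharp bound given by Merkurjev's index reduction theorem.

**Proof.** Let $s$ be the index of $A_{k(X)}$, a divisor of $p^m$. Extend a simple $A_{k(X)}$-module to a coherent $A\otimes\mathcal O_X$-module. Over $\bar k$, Morita equivalence turns it into a coherent sheaf $\mathcal E$ of rank $s$.

The cohomology groups of the original sheaf and of its twists are $A$-modules. Hence $p^m$ divides $\chi(\mathcal E(n))$ for all $n$. Write $i:X\to\mathbf P^N$ for the inclusion and $x=1-[\mathcal O(-1)]$. The functionals $\chi(\,\cdot\,(n))$ span the dual of $K_0(\mathbf P^N)=\mathbf Z[x]/x^{N+1}$, so
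$$i_*[\mathcal E]\in p^mK_0(\mathbf P^N). \tag{2}$$

The pair $(X_{\bar k},\mathcal E)$ is defined over a finitely generated field, so we may now work over $\mathbf C$. Put $j=\lfloor N/2\rfloor$. By the Lefschetz hyperplane theorem, for $a<j$ the group $H^{2a}(X,\mathbf Z)$ is generated by the $a$-th power of the hyperplane class. So the corresponding quotient of the skeletal filtration on topological $K^0(X)$ is generated by $x^a$.

Subtracting multiples of $1,x,\dots,x^{j-1}$ in turn, we find $\phi\in\mathbf Z[x]$ with $\phi(0)=s$ such that the Chern character of $[\mathcal E]-\phi(x)$ vanishes in $H^{2a}$ for $a<j$. By Riemann–Roch, $i_*([\mathcal E]-\phi(x))$ is divisible by $x^{j+1}$.

Now $i_*1=1-(1-x)^d$. Write this as $x\psi(x)$. Then (2) gives
$$\phi\psi\equiv0\pmod{(p^m,x^j)}.$$

Modulo $p$, the series $\psi$ is $x^{q-1}$ times a unit. Hence $\phi=p\phi_1+x^{j-q+1}\phi_2$ for some $\phi_1,\phi_2\in\mathbf Z[x]$, and
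$$\phi_1\psi\equiv0\pmod{(p^{m-1},x^{j-q+1})}.$$
After $m$ such steps we obtain $\phi\equiv0\pmod{(p^m,x^{j-m(q-1)})}$. Since $j>m(q-1)$, it follows that $p^m$ divides $\phi(0)=s$. ∎

### 3.2. Proof of Theorem 2

Let $k=\mathbf C(a_1,b_1,\dots,a_m,b_m)$, and let $A$ be the tensor product of the degree $p$ symbol algebras $(a_i,b_i)$. It is a division algebra of exponent $p$.

Consider a smooth hypersurface of degree $d\ge2$ with $N\ge d^r$, and put $q=d_p$. If $q=1$, the inequality of Proposition 3.1 holds because $N\ge2$. If $q\ge p$, it holds because $(q^r-2)/(q-1)$ increases with $q$, so that
$$N\ge q^r\ge2m(q-1)+2.$$

Form a tower as in section 2.2, this time using the function fields of these hypersurfaces. The index of $A$ is preserved at every step, and hence over the union $F$.

The class of $A$ is a sum of $m$ symbols. It is not a sum of fewer, because its index is $p^m$. ∎

### 3.3. The role of singularities

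The next result extends Artin's argument for $p=2,3$. It shows that the conclusion is reversed if singular systems are allowed and only the $p$-parts of their degrees are counted.

**Proposition 3.2.** *Let $F$ be $p$-special of characteristic $0$. Suppose that every system of forms on $\mathbf P^N_F$ with $N\ge\sum(d_j)_p^2$ has a zero. Then every element of $K_2^M(F)/p$ is a symbol. This applies to the field constructed in section 2.2 for $r=2$.*

**Proof.** Let $D,D'$ be division algebras of degree $p$. Consider the pairs $(x,x')\in D\times D'$ of elements of trace zero with the same reduced characteristic polynomial. They are given by forms of degrees $2,\dots,p$ on $\mathbf P^{2p^2-3}$.

Since $2p^2-3\ge(p-2)+p^2$, there is a non-zero pair. It provides a common maximal subfield of $D$ and $D'$, which is a Kummer extension because $F$ is $p$-special. So any two symbols have a common slot, and their sum is a symbol. ∎

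## 4. Zero-cycles over $p$-adic fields

In this section $K$ is a finite extension of $\mathbf Q_p$. The results of sections 1 and 2 are applied to an arbitrary prime $\ell$, which may equal $p$. Thus $I_2=(\ell,v_1)$.

### 4.1. Characteristic numbers of varieties without points

**Proposition 4.1.** *Let $Y$ be a smooth projective $K$-variety with a regular model $\mathcal Y$. Suppose that $\ell$ divides the index of $Y$. Then $\int_YG(L)\in I_2$ for every line bundle $L$ and every $G\in\mathbb L[[x]]$.*

**Proof.** The argument has four steps.

*Step 1: the special fibre.* Choose a finite unramified extension $K'/K$, with group $\Gamma$, over which all components of the special fibre are geometrically irreducible. Unramified base change of degree prime to $\ell$ preserves the hypotheses and the integral. So we may assume that $\Gamma$ is an $\ell$-group.

Over $\mathcal O_{K'}$, write the special fibre as $\sum m_\alpha D_\alpha$. The multiplicity is constant on each $\Gamma$-orbit $O$ of components; call it $m_O$. We claim that
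$$\ell\mid m_O\,|O|\quad\text{for every orbit }O. \tag{3}$$

Otherwise, the special fibre of $\mathcal Y$ has a geometrically irreducible component whose multiplicity $m$ is prime to $\ell$. By Lang–Weil, this component contains a closed point of degree $f$ prime to $\ell$ at which the reduced special fibre is smooth. A regular one-dimensional subscheme of $\mathcal Y$ meeting the component transversally at this point yields a closed point of $Y$ of degree $mf$. This contradicts the hypothesis.

*Step 2: a linear functional.* Extend $L$ to a line bundle $\mathcal L$ on $\mathcal Y$. Let $T$ be the virtual tangent bundle of $\mathcal Y$ over $\mathcal O_K$, and put
$$\Theta=G\big(e(c_1\mathcal L)\big)\,c(-T).$$

Introduce a variable $z_\alpha$ for each component. Define a $\mathbf Z[\mathbf b]$-linear functional $\lambda$ on power series without constant term by
$$\lambda(z_\alpha P)=\deg\Big(P\big(c_1\mathcal O(D_\beta)\big)_\beta\;\Theta\cap[D_\alpha]\Big).$$
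Degrees are taken over the residue field of $K'$.

This is well defined, because for $\alpha\neq\beta$ both $c_1\mathcal O(D_\beta)\cap[D_\alpha]$ and $c_1\mathcal O(D_\alpha)\cap[D_\beta]$ are represented by $D_\alpha\cap D_\beta$. The functional vanishes on monomials of large degree. It is invariant under the action of $\Gamma$ on the variables.

Put $x_\alpha=e(z_\alpha)$. Each $D_\alpha$ is a Cartier divisor on a regular scheme, hence a local complete intersection. Its virtual tangent bundle is $T-\mathcal O(D_\alpha)+1$. Therefore, for $P\in\mathbb L[[x_\beta]]$,
$$\lambda(x_\alpha P)=\int_{D_\alpha}P\big(\mathcal O(D_\beta)\big)_\beta\;G(\mathcal L).$$
This lies in $\mathbb L$ by Lemma 1.1.

Let $z=\sum m_\alpha z_\alpha$. Since intersection numbers are preserved by specialization [F, 20.3], we have $\lambda(z)=\int_YG(L)$. The special fibre is a principal divisor, so $\lambda(zP)=0$ whenever $P$ has no constant term. Put
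$$\sigma=e(z)=\bigoplus_\alpha\,[m_\alpha](x_\alpha)\in\mathbb L[[x_\alpha]].$$
We obtain, for all $P\in\mathbb L[[x_\alpha]]$,
$$\lambda(\sigma P)=P(0)\int_YG(L). \tag{4}$$

*Step 3: reduction modulo $\ell$.* Introduce a variable $t_O$ for each orbit. Let
$$\rho:(\mathbb L/\ell)[[x_\alpha]]\to(\mathbb L/\ell)[[t_O]]$$
send $x_\alpha$ to $t_O$ for $\alpha\in O$.

A $\Gamma$-invariant series is a combination of invariant monomials and of sums over non-trivial orbits of monomials. These orbits have size divisible by $\ell$, so their sums are killed both by $\rho$ and by $\lambda$ modulo $\ell$. The invariant monomials are mapped bijectively by $\rho$ to the monomials in the $t_O^{|O|}$.

Hence $\rho$ maps the invariant series onto
$$B=(\mathbb L/\ell)\big[\big[\,t_O^{|O|}\,\big]\big],$$
and $\lambda$ induces a functional $\bar\lambda$, with values in $\mathbb L/\ell$, on the elements of $B$ without constant term.

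By (3) we may define
$$y=\bigoplus_O\big[m_O|O|/\ell\big](t_O),\qquad w=y^\ell .$$
Then $\rho(\sigma)=[\ell](y)=V(w)$ by (L1).

We check that $w\in B$. If $|O|=\ell^a$ with $a\ge1$, then (L1) shows that $[m_O\ell^{a-1}](t_O)$ is a series in $t_O^{\ell^{a-1}}$. The $\ell$-th power of $y$ therefore involves $t_O$ only through $t_O^{\ell^a}$. Orbits of size one impose no condition.

Lifting $w^j$ to an invariant series and applying (4) gives, in $\mathbb L/\ell$,
$$\bar\lambda\big(V(w)\big)=\int_YG(L),\qquad \bar\lambda\big(V(w)\,w^j\big)=0\quad(j\ge1). \tag{5}$$

*Step 4: conclusion.* Put $a_j=\bar\lambda(w^j)$, which is zero for large $j$. For $j\ge1$, the second relation in (5) expresses $v_1a_{j+1}$ as a combination of the $a_i$ with $i>j+1$.

The ring $\mathbb L/\ell$ is a domain and $v_1\ne0$ in it. Descending induction therefore gives $a_j=0$ for all $j\ge2$. The first relation in (5) now reads
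$$\int_YG(L)\equiv v_1a_1\pmod \ell.\qquad ∎$$

### 4.2. Proof of Theorem 3

Fix a prime $\ell$, and recall that $\kappa_2$ kills $I_2$. We show in each case that the index of $X$ is prime to $\ell$.

(1) Lemma 2.2 gives a polynomial $G$ with $\int_XG(\mathcal O(1))\notin I_2$. Apply Proposition 4.1 to $X$.

(2) Lemma 2.2 gives a smooth projective connected $Y\to X$ with $\kappa_2([Y])\ne0$. By Proposition 4.1 the index of $Y$ is prime to $\ell$, and hence so is that of $X$.

(3) Let $\ell\ne p$. As in (2), it suffices to show that $\kappa_2([Y])=0$ for every smooth projective connected $Y$ whose index is divisible by $\ell$. We use induction on $\dim Y$.

By Gabber's theorem [IT, Theorem 2.4], there is an alteration $Y'\to Y$ of degree $n$ prime to $\ell$ such that $Y'$ has a regular model. Formula (1) gives
$$[Y']=n[Y]+\sum a_i[\tilde Z_i],$$
where the $\tilde Z_i$ map to $Y$ and have smaller dimension. The indices of $Y'$ and of the $\tilde Z_i$ are divisible by $\ell$. So $\kappa_2$ kills $[Y']$ by Proposition 4.1, and it kills each $[\tilde Z_i]$ by induction. Hence $\kappa_2([Y])=0$. ∎
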